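\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[breaklinks,colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Pp}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fc}{\mathfrak c}
\newcommand{\HH}{\mathfrak H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\br}{\mathbf r}
\newcommand{\bI}{\mathbf I}
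\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\rsum}{\sideset{}{^{\mathrm{reg}}}\sum}

\title[The loop axiom for normal crossings pairs]{Relative Gromov--Witten theory of normal crossings pairs and the loop axiom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct relative Gromov--Witten cycles with contact orders of both signs for every normal crossings divisor, simple or not. We show that they form a full CohFT when the sum over contact orders at a node is Abel summed. For simple normal crossings, the loop axiom becomes a finite sum after $2g+1$ summations by parts in each contact order, and this number is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

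Let $X$ be a smooth complex projective variety and $D\subset X$ a divisor. Curves with prescribed tangency along $D$ can be counted with relative stable maps, or with twisted stable maps to the root stack $X_{D,r}$. Suppose that $D$ is smooth and $r$ is large. The two counts agree in genus zero \cite{ACW}. In higher genus the orbifold count is a polynomial in $r$, and the relative count is its constant term \cite{TY20}.

Fan, Wu and You used markings of age close to $1$ to introduce negative contact orders \cite{FWY20,FWY21}. The main results of \cite{FWY21} are that polynomiality persists in all genera, and that the constant terms form a partial cohomological field theory (CohFT). In other words, they satisfy all the CohFT axioms but the loop axiom. Tseng and You extended both results to simple normal crossings divisors \cite{TY23}. The loop axiom fails because it calls for a sum over all contact orders at a node, and this sum diverges \cite[Example 3.17]{FWY21}. Both \cite{FWY21} and \cite{TY23} ask for a replacement.

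We answer this question, and we remove the hypothesis that the crossings are simple. Everything rests on Theorem \ref{thm:tame}, which describes the cycles of root stacks for all ages at once. It has two consequences. The first is that relative cycles exist in all genera for any normal crossings pair, such as $\Pp^2$ with a nodal cubic (Corollary \ref{cor:poly}). The second is that they satisfy the gluing axiom for every graph (Theorem \ref{thm:cohft}).

\subsection{The loop axiom}

Suppose that a function $F$ on $\Z$ agrees with a polynomial $Q$ outside a finite set. Its \emph{regularized sum} is
\[
\rsum_{k\in\Z}F(k)=\sum_{k\in\Z}\big(F(k)-Q(k)\big).
\]
This is the value given by Abel summation. Our main result is the following.
\begin{quote}
For every normal crossings pair $(X,D)$, each sum over a contact order in the gluing axioms is of this kind. With these sums regularized, relative Gromov--Witten theory satisfies all the axioms of a CohFT, including the loop axiom.
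\end{quote}
The gluing identities hold in Chow groups, and they hold for the whole polynomial in $r$, not only for its constant term.

For example, let $D$ be smooth and let $\xi:\bM_{g,n+2}\to\bM_{g+1,n}$ be the gluing map. Let $F(k)$ be the genus $g$ class with two extra markings of contact orders $k$ and $-k$, contracted with the diagonal. Write $\nabla F(k)=F(k)-F(k-1)$. Then
\[
\xi^*\Omega_{g+1,n}=-\sum_{k\in\Z}\binom{k}{2g+1}\nabla^{2g+1}F(k),
\]
and the sum is finite in each curve class (Theorem \ref{thm:finite}). The exponent $2g+1$ cannot be lowered, and no other symmetric linear summation rule gives a valid loop axiom (Proposition \ref{prop:sharp}).

The closest earlier work is by You \cite{You}, for smooth $D$. He proved polynomiality for one pair of ``mid-ages'' $k/r$, $1-k/r$, and deduced a loop identity with a cutoff and a correction term built from orbifold classes \cite[Theorems 1.3 and 1.8]{You}. The idea of summing the orbifold loop axiom over the mid-ages is his, and for smooth $D$ our regularized axiom is an intrinsic form of his identity. In that case what we add is the optimal finite form and the uniqueness. To our knowledge no loop axiom was known for these cycles when the components of $D$ meet, and the cycles had not been constructed when a component meets itself. Herr, Holmes and Spelier \cite{HHS} prove a loop theorem for different classes, the pierced logarithmic classes of simple normal crossings pairs. It holds after multiplication by certain classes that may be nilpotent. Relative Virasoro operators for smooth pairs, one motivation for the question, were constructed by another route in \cite{GWY}.

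\subsection{Root stacks with arbitrary ages}

Let $\fc^r(a)$ be the cycle of $X_{D,r}$ with ages $a_b/r$, normalized by a power of $r$. Theorem \ref{thm:tame} says that for large $r$
\[
\sum_{0<a_b<r}\fc^r(a)\prod_b x_b^{a_b}=\frac{\mathsf N(r,x_b,x_b^r)}{\prod_{b<b'}(x_b-x_{b'})^M},
\]
where $\mathsf N$ is a fixed Laurent polynomial with no negative power of $r$. Expressions of this shape are closed under gluing. This gives the loop axiom. It also allows an induction on the singularities of $D$ by degeneration, in which arbitrary ages occur even if one starts with small ones.

The polynomiality theorem of \cite{FWY21} is an input to our proof. We also borrow several ideas. Approximating the Picard stack by maps to projective spaces is from \cite{BHPSS}. Reducing to one divisor at a time follows \cite{BNR}. Reading off information from the poles in a localization formula is from \cite{CJ}. Our treatment of sums over weightings is related to Pixton's polynomiality theorem \cite[Appendix A]{JPPZ17} and to Zagier's formula \cite[Section 6.3]{BMP}.

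We do not allow $X$ itself to be a stack. When the crossings are not simple, we do not determine the optimal number of summations by parts. For singular $D$ we do not compare our cycles with logarithmic ones.

\section{Orbifold theory of normal crossings pairs}

\subsection{Root stacks}
Let $X$ be a smooth projective variety, possibly disconnected. Let $D$ be a reduced divisor with normal crossings in the \'etale topology. We fix a decomposition
\[
D=D_1+\dots+D_s
\]
into unions of irreducible components, and call the indices \emph{colors}. The $D_j$ may be singular. A \emph{branch} of $D_j$ at $x$ is a point over $x$ of the normalization $\widetilde D_j$. The \emph{depth} of $D_j$ is the largest number of its branches at a point.

For $\br=(r_1,\dots,r_s)$, the root stack $X_{D,\br}$ is obtained \'etale locally by taking the $r_j$th root of each branch of $D_j$ \cite{MO}. It is a smooth proper Deligne--Mumford stack with coarse space $X$. We write $\br\gg0$ when all $r_j$ are large.

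A \emph{type} is a finite set $J$ with a coloring $c:J\to\{1,\dots,s\}$. Put $r_b=r_{c(b)}$ for $b\in J$. Let $D_J$ be the space of points $x\in X$ together with a color-preserving injection from $J$ to the branches at $x$. It is smooth and projective, $D_\emptyset=X$, and the group $\Aut J$ of color-preserving permutations acts freely on it. Sums over $J$ run over the finitely many isomorphism classes with $D_J\neq\emptyset$. An \emph{age vector} is an $a\in\Z^J$ with $0<a_b<r_b$ for all $b$. The coarse space of the inertia stack of $X_{D,\br}$ is
\[
\coprod_J\big(D_J\times\{\text{age vectors}\}\big)/\Aut J .
\]

\subsection{Orbifold cycles}
Fix a genus $g$, a curve class $\beta$ and types $\bI=(I_1,\dots,I_n)$, with $\beta\neq0$ or $2g-2+n>0$. Put $I=\coprod I_i$ and
\[
\bM_{g,\bI,\beta}=\bM_{g,n}(X,\beta)\times_{X^n}\prod_iD_{I_i}.
\]
For an age vector $a\in\Z^I$, let $\bM_{g,a,\beta}(X_{D,\br})$ be the moduli of twisted stable maps \cite{AGV} with the following extra data. The branches along which the $i$th marking has nonzero age are labeled by $I_i$, and the age along $b$ is $a_b/r_b$. The marking gerbes are not trivialized. Let $\tau$ be the forgetful map to $\bM_{g,\bI,\beta}$. We define
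\[
\fc^\br_{g,\bI,\beta}(a)=\prod_{j=1}^sr_j^{\rho_j}\cdot\tau_*[\bM_{g,a,\beta}(X_{D,\br})]^\vir,
\qquad
\rho_j=\frac1{r_j}\Big(\sum_{c(b)=j}a_b-\int_\beta D_j\Big).
\]
The moduli space is empty unless all $\rho_j$ are integers.

Chow groups have rational coefficients. Mapping stacks and fiber products carry their natural derived structures \cite{STV}. A quasi-smooth morphism $\phi$ has a virtual pullback $\phi^!$. Virtual pullbacks are functorial, and they commute with each other and with proper pushforward \cite{Man,Khan}.

It is convenient to give all nodes the same order. Let $\fM$ be the stack of marked prestable curves. Let $\fM^\ell$ be the smooth stack of \emph{$\ell$-twisted curves}, which have stabilizer $\boldsymbol\mu_\ell$ at every node and marking \cite{Ols}. Locally, $\fM^\ell\to\fM$ extracts $\ell$th roots of the smoothing parameters of the nodes. For a Deligne--Mumford stack $S$ over $\fM$, the projection
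\[
\eta:S^\ell=S\times_\fM\fM^\ell\to S
\]
is therefore flat and proper of degree one, and it is an isomorphism on coarse spaces. So $\eta^*$ and $\eta_*$ are inverse to each other.

If every $r_j$ divides $\ell$, we may define $\fc^\br$ using all maps from $\ell$-twisted curves whose coarse map is stable, representable or not. Indeed, their moduli stack is obtained from the usual one by extracting further roots of the smoothing parameters. This is a flat base change of degree one, and it preserves the relative obstruction theory.

\subsection{Gluing}
Write $\Delta_J^!$ for the Gysin map of the diagonal of $D_J$.

\begin{lem}\label{lem:node}
Consider a quasi-smooth family of $\boldsymbol\mu_\ell$-gerbes with two maps to $X_{D,\br}$. Form the derived stack of isomorphisms between the two maps, and push its virtual class forward to the locus where the coarse maps agree. The result is
\[
\sum_J\frac1{|\Aut J|}\sum_k\Big(\prod_{b\in J}r_b\Big)\Delta_J^![S_{J,k}]^\vir .
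\]
Here $k$ runs over age vectors, and $S_{J,k}$ is the part of the base where both maps have ages $k$, with the branches of each labeled by $J$.
\end{lem}
\begin{proof}
Let $S$ be the base. The stack of maps from the gerbe to $X_{D,\br}$ is smooth over $S$ and decomposes according to $(J,k)$. Labeling the branches accounts for the factor $1/|\Aut J|$. A labeled piece $Z$ is a $\prod_{b\in J}\boldsymbol\mu_{r_b}$-gerbe over the root stack of $S\times D_J$ along the remaining branches. Hence $Z$ is flat over $S\times D_J$, and the diagonal $Z\to Z\times_{S\times D_J}Z$ is proper and surjective of degree $\prod_{b\in J}r_b$. Pull back this relation along the two maps.
\end{proof}

Let $G$ be a prestable graph with $e(G)$ oriented edges, and let $\xi_G:\prod_v\fM_{g_v,n_v}\to\fM_{g,n}$ be its gluing map. The gluing axiom of \cite[Sections 5 and 6]{AGV} takes the form
\begin{equation}\label{eq:orbglue}
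\xi_G^!\,\fc^\br_{g,\bI,\beta}(a)=\sum_{\sum\beta_v=\beta}\ \sum_{J}\frac1{|\Aut J|}\sum_{k}\Delta_J^!\prod_v\fc^\br_v(a,k,r-k).
\end{equation}
Now $J=(J_e)$ is a choice of type for each edge, $\Aut J=\prod\Aut J_e$, and $k=(k_b)$ runs over age vectors for $\coprod J_e$. The two halves of an edge have ages $k_b/r_b$ and $1-k_b/r_b$, and $\fc_v^\br$ is the cycle with the data of the vertex $v$. We suppress the pushforward to the stack of stable maps with a $G$-decomposition.

To check the constants, use $\ell$-twisted curves. The ramification of $\fM^\ell\to\fM$ gives a factor $\ell^{e(G)}$, and the gerbe of gluings of the twisted pieces has degree $\ell^{-e(G)}$. The factor $\prod r_b$ from Lemma \ref{lem:node} is absorbed by the normalization, because $\sum_v\rho_j(v)-\rho_j$ is the number of elements of color $j$ in $\coprod J_e$.

\section{Relative theory of normal crossings pairs in all genera}

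\subsection{Relative theory as a constant term}
For a colored finite set $I$, put
\[
\cR_I=\Q[\br]\big[x_b^{\pm1},y_b^{\pm1}:b\in I\big]\big[(x_b-x_{b'})^{-1}:b\ne b',\ c(b)=c(b')\big].
\]
Let $V$ be a $\Q$-vector space. A \emph{family} is a collection $\Phi$ of Laurent polynomials in the $x_b$ with coefficients in $V$, one for each $\br\gg0$.

\begin{defn}
A family is \emph{tame} if, for all $\br\gg0$, it is obtained from a single element of $\cR_I\otimes V$ by substituting $y_b=x_b^{r_b}$.
\end{defn}

\begin{thm}\label{thm:tame}
Let $(X,D)$ be any normal crossings pair, and fix $g,\bI,\beta$. Then the family
\[
\sum_a\fc^\br_{g,\bI,\beta}(a)\,x^a\in A_*(\bM_{g,\bI,\beta})[x_b:b\in I],
\]
where the sum is over all age vectors, is tame.
\end{thm}

The proof occupies Section \ref{sec:proof}. Here we draw the consequences. Tameness is clearly preserved by sums, by linear maps of $V$, by products, by multiplication by $r_j$, and by the operators $x_b\partial/\partial x_b$. We need three more operations.

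\begin{lem}\label{lem:ops}
Fix $d,m\in\Z$. The following operations preserve tameness.
\begin{enumerate}
\item Setting $x_b=x_{b'}$, where $c(b)=c(b')$.
\item Taking the coefficient of $x_b^{d+mr_b}$.
\item Taking the homogeneous part of degree $d+mr_j$ in the variables of color $j$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For large $M$, the family $(x_b-x_{b'})^M\Phi$ is represented without $x_b-x_{b'}$ in the denominator. Apply $\frac1{M!}(\partial/\partial x_b)^M$ and then set $x_b=x_{b'}$.

(2) By partial fractions in $z=x_b$, the family is a linear combination over $\cR_{I\setminus b}\otimes V$ of terms
\[
z^{d'+m'r_b}\quad\text{and}\quad z^{d'+m'r_b}(1-z/x_{b'})^{-l},\qquad c(b')=c(b).
\]
Expand at $z=0$ and put $\nu=d-d'+(m-m')r_b$. The sign of $\nu$ is constant for large $r_b$. The required coefficient in the first term is $\delta_{\nu,0}$. In the second it is $\binom{\nu+l-1}{l-1}x_{b'}^{-\nu}$ if $\nu\ge0$, and $0$ otherwise. All of these come from $\cR_{I\setminus b}$.

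(3) The denominators are homogeneous. For large $r_j$, the operation selects a fixed set of monomials of the numerator.
\end{proof}

Let $\Phi$ be a tame family whose exponents are age vectors. For $\mu\in(\Z\setminus0)^I$, let $\mu^\br$ be the age vector congruent to $\mu$. Its entries are $\mu_b$ for $\mu_b>0$ and $r_b+\mu_b$ for $\mu_b<0$. By Lemma \ref{lem:ops}(2), the coefficient of $x^{\mu^\br}$ is given for $\br\gg0$ by a polynomial
\[
\Phi[\mu]\in V[\br].
\]

\begin{cor}\label{cor:poly}
For every normal crossings pair and all $\mu\in(\Z\setminus0)^I$, the cycle $\fc^\br_{g,\bI,\beta}(\mu^\br)$ is given for $\br\gg0$ by a polynomial $\fc_{g,\bI,\beta}[\mu]\in A_*(\bM_{g,\bI,\beta})[\br]$.
\end{cor}

\begin{defn}
The \emph{relative Gromov--Witten cycle} with contact orders $\mu$ is the value of $\fc_{g,\bI,\beta}[\mu]$ at $\br=0$.
\end{defn}

The cycle vanishes unless $\sum_{c(b)=j}\mu_b=\int_\beta D_j$ for all $j$. In that case $\rho_j$ is the number of negative $\mu_b$ of color $j$. So we recover the cycles of \cite{FWY21} when $D$ is smooth, and those of \cite{TY23} when every $D_j$ is smooth. Merging two colors amounts to setting two of the $r_j$ equal, so the relative theory does not depend on the coloring.

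\begin{rmk}
The expansion of $\prod(x_b-x_{b'})^{-M}$ is a unimodular vector partition function. By \cite{Stu}, Theorem \ref{thm:tame} therefore also shows that $\fc^\br(a)$ is piecewise polynomial in $\br$ and $a$ jointly. There are finitely many walls, each of the form $\sum_{b\in S}a_b=d+mr_j$.
\end{rmk}

\subsection{Regularized sums}
Fix a color and let $r$ be its variable.

\begin{defn}
A function $F:\Z\to V[\br]$ is \emph{summable} if there is a polynomial $Q(k)$ with coefficients in $V[\br]$ such that $F(k)=Q(k)$ for $k\gg0$ and $F(k)=Q(k+r)$ for $k\ll0$. Then $\sum_{A\le k<B}F(k)$ is a polynomial $S(A,B)$ for $A\ll0\ll B$, and we set
\[
\rsum_kF(k)=S(0,r).
\]
A function on $\Z\setminus0$ is first extended by zero.
\end{defn}

Explicitly, choose a polynomial $T$ with $T(k+1)-T(k)=Q(k)$. For large $N$,
\begin{equation}\label{eq:reg}
\rsum_kF(k)=\sum_{|k|\le N}F(k)+T(r-N)-T(N+1).
\end{equation}
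At $\br=0$ this is $\sum_k(F(k)-Q(k))$, as in the introduction. It is also an Abel sum: the series $\sum_{k\ge0}F(k)x^k$ and $\sum_{k<0}F(k)x^k$ are then expansions of rational functions, whose sum is the Laurent polynomial $\sum_k(F(k)-Q(k))x^k$.

Now let $\Phi$ be a tame family on $I\sqcup\{+,-\}$ whose exponents are age vectors, where $+$ and $-$ have the chosen color. Define $\tr\Phi$ by setting $x_+=x_-=z$ and taking the coefficient of $z^r$. This sums the coefficients with $a_++a_-=r$. By Lemma \ref{lem:ops}, $\tr\Phi$ is tame.

\begin{lem}\label{lem:trace}
Fix $\mu\in(\Z\setminus0)^I$. For $\br\gg0$, let $f_\br(k)$ be the coefficient of $x^{\mu^\br}x_+^kx_-^{r-k}$ in $\Phi$. There are an integer $N$ and a polynomial $Q(k,\br)$ with $f_\br(k)=Q(k,\br)$ for $N<k<r-N$. The function $k\mapsto\Phi[\mu,k,-k]$ is summable, and
\[
(\tr\Phi)[\mu]=\rsum_{k\ne0}\Phi[\mu,k,-k].
\]
\end{lem}
\begin{proof}
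Take the coefficient of $x^{\mu^\br}$, then the homogeneous part of degree $r$, and put $x_+=x$, $x_-=1$. By Lemma \ref{lem:ops},
\[
\sum_{0<k<r}f_\br(k)x^k=(1-x)^{-M}\sum_mx^{mr}A_m(\br,x),
\]
with finitely many $A_m\in V[\br,x^{\pm1}]$. Comparing degrees for large $r$ shows that $A_m=0$ unless $m\in\{0,1\}$. Expand at $x=0$. The term with $m=1$ does not affect the coefficients with $k<r-N$, and the coefficients of $(1-x)^{-M}A_0$ are polynomial in $k$ for $k>N$. This gives $Q$.

Put $F(k)=\Phi[\mu,k,-k]$. For fixed $k$ and $\br\gg0$, it equals $f_\br(k)$ if $k>0$ and $f_\br(r+k)$ if $k<0$. Hence $F(k)=Q(k,\br)$ for $k>N$ and $F(k)=Q(k+r,\br)$ for $k<-N$. Finally,
\[
\sum_{0<k<r}f_\br(k)=\sum_{0<|k|\le N}F(k)+\sum_{N<k<r-N}Q(k,\br),
\]
which is \eqref{eq:reg}.
\end{proof}

\subsection{Relative theory forms a CohFT}
The state space is the space of coinvariants
\[
\HH=\bigoplus_J\Big(\bigoplus_{k\in(\Z\setminus0)^J}H^*(D_J,\Q)\Big)_{\Aut J}.
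\]
Write $[\alpha]_k$ for the class of $\alpha\in H^*(D_J)$ in the summand $k$. The unit is $1\in H^*(X)$. Different types are orthogonal, and
\[
([\alpha]_k,[\alpha']_{k'})=\sum_{\sigma\in\Aut J,\ \sigma^*k'=-k}\int_{D_J}\alpha\cup\sigma^*\alpha'.
\]
For smooth $D$ this is the state space of \cite{FWY21}. Let $\sum_ie_i\otimes e^i$ be the class of the diagonal of $D_J$. The inverse of the pairing is the infinite sum
\[
\sum_J\frac1{|\Aut J|}\sum_{k}\sum_i[e_i]_k\otimes[e^i]_{-k}.
\]
For $2g-2+n>0$, let $\pi:\bM_{g,\bI,\beta}\to\bM_{g,n}$ be the forgetful map and define
\[
\Omega_{g,n}([\alpha_1]_{\mu_1},\dots,[\alpha_n]_{\mu_n})=\sum_\beta q^\beta\,\pi_*\Big(\prod_i\ev_i^*\alpha_i\cap\fc_{g,\bI,\beta}[\mu]\Big).
\]
The coefficient of $q^\beta$ lies in $H^*(\bM_{g,n})[\br]$. Odd classes follow the Koszul sign rule, and regularized sums are taken for each $\beta$ separately.

\begin{thm}\label{thm:cohft}
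Let $(X,D)$ be any normal crossings pair.
\begin{enumerate}
\item For every prestable graph $G$ and all contact orders $\mu$,
\[
\xi_G^!\,\fc_{g,\bI,\beta}[\mu]=\sum_{\sum\beta_v=\beta}\ \sum_J\frac1{|\Aut J|}\rsum_k\Delta_J^!\prod_v\fc_v[\mu,k,-k].
\]
The last sum is an iterated regularized sum over the $k_b\in\Z\setminus0$. It exists in every order and does not depend on the order.
\item The classes $\Omega_{g,n}$ satisfy the symmetry, unit, splitting and loop axioms of a CohFT, with the sum over $k$ in the inverse pairing regularized. In particular, for $\xi:\bM_{g,n+2}\to\bM_{g+1,n}$ and $\underline\alpha\in\HH^n$,
\[
\xi^*\Omega_{g+1,n}(\underline\alpha)=\sum_J\frac1{|\Aut J|}\rsum_k\sum_i\Omega_{g,n+2}(\underline\alpha,[e_i]_k,[e^i]_{-k}).
\]
\end{enumerate}
These identities hold over $\Q[\br]$. Setting $\br=0$, relative Gromov--Witten theory is a CohFT.
\end{thm}
\begin{proof}
Fix $(\beta_v)$ and $J$; there are finitely many choices. Form the generating series of $\Delta_J^!\prod_v\fc^\br_v$, with independent age vectors on all legs and half-edges. It is tame by Theorem \ref{thm:tame}. The sum over $k$ in \eqref{eq:orbglue} is obtained by applying $\tr$ once for each $b\in\coprod J_e$, in any order. Every intermediate family is tame, so Lemma \ref{lem:trace} applies at every stage. This proves (1).

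For each $\br$, the classes defined by the $\fc^\br$ form the orbifold Gromov--Witten CohFT of $X_{D,\br}$, up to rescaling the sectors and the Novikov variables. Its symmetry and unit axioms involve no sum over ages, so they pass to the polynomials. The same holds for $\Omega_{0,3}(\alpha,\alpha',1)=(\alpha,\alpha')$. Its splitting and loop axioms are the cohomological form of \eqref{eq:orbglue}, and the argument for (1) applies to them. Finally, \eqref{eq:reg} commutes with setting $\br=0$.
\end{proof}

If every $D_j$ is smooth, the contact orders at a separating edge are determined by the other data. So Theorem \ref{thm:cohft} contains the partial CohFTs of \cite{FWY21,TY23}. If $D_j$ meets itself, only the sum of the $k_b$ of color $j$ is determined in this way. That is why we regularize the splitting axiom too.

\begin{ex}
Take $g=0$, $n=1$, $\beta=0$, $\underline\alpha=1$ and $\br=0$. Since $\Aut J$ acts freely on $D_J$, the Lefschetz formula shows that the summand in the loop axiom is $\chi(D_J)$ for all $k$. Since $\sum^{\mathrm{reg}}_{k\neq0}1=-1$, the part of $\Omega_{1,1}(1)$ in $q^0H^0(\bM_{1,1})$ is
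\[
\sum_J\frac{(-1)^{|J|}}{|\Aut J|}\chi(D_J)=\chi(X\setminus D).
\]
For $(\Pp^1,\mathrm{pt})$, the divergent series of \cite[Example 3.17]{FWY21} becomes $2-1=1$, which is the correct value. For $\Pp^2$ with a nodal cubic we get $3-2+\frac12\cdot2=2$.
\end{ex}

\section{Rationality of orbifold cycles}\label{sec:proof}

This section proves Theorem \ref{thm:tame}. We first treat smooth divisors. We then transfer the result to divisors whose branches can be separated by a finite \'etale cover of $X$. Such a cover need not exist, as the nodal cubic shows, so in the last step we degenerate $X$.

We use the following result of Fan, Wu and You, which for positive contact orders is the cycle form of \cite{TY20}.

\begin{thm}[{\cite[Theorems 3.1 and 3.13]{FWY21}}]\label{thm:FWY}
Let $D$ be smooth, and fix $g,\bI,\beta$ and $\mu$. Then $\fc^r_{g,\bI,\beta}(\mu^r)$ is a polynomial in $r$ for $r\gg0$. If all $\mu_b$ are positive, its constant term is the pushforward of the virtual class of the moduli of relative stable maps.
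\end{thm}

\subsection{Smooth pairs}\label{sec:smooth}
Let $D$ be smooth, with $s=1$ and $L=N_{D/X}$. We recall two formulas.

Let $\sqrt[r]{D/L}$ be the gerbe of $r$th roots of $L$. Consider twisted stable maps to it with ages $a_i/r$, where $0\le a_i<r$. Let $\mathcal L_r$ be the universal root on the universal curve, and let $\epsilon$ be the map to $\bM_{g,n}(D,\beta)$. Put
\[
\mathsf C_j=\epsilon_*\big(c_j(-R\pi_*\mathcal L_r)\cap[\bM_{g,a,\beta}(\sqrt[r]{D/L})]^\vir\big),\qquad
\mathsf H(t)=\sum_{j\ge0}(t/r)^{g-1-j}\mathsf C_j .
\]
Chiodo's formula with a target \cite{Chi}, \cite[Sections 2.3 and 2.4]{JPPZ20} has the form
\begin{equation}\label{eq:chiodo}
\mathsf C_j=\sum_\Gamma r^{2g-1-h^1(\Gamma)}\sum_w\mathsf P_{\Gamma,j}(w/r,1/r).
\end{equation}
Here $\Gamma$ runs over the finite set of $D$-valued stable graphs. The $\mathsf P_{\Gamma,j}$ are polynomials with coefficients in $A_*(\bM_{g,n}(D,\beta))$, independent of $r$ and $a$. The weightings $w$ are the maps from half-edges to $\{0,\dots,r-1\}$ which equal $a$ on the legs, have sum $0$ mod $r$ on each edge, and have sum $\int_{\beta_v}c_1(L)$ mod $r$ at each vertex. There are at most $r^{h^1(\Gamma)}$ of them.

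Next let $P_r$ be the $r$th root stack of $\Pp_D(L\oplus\sO)$ along the zero section. Consider connected stable maps to $P_r$ relative to the infinity section $D_\infty$, with fixed discrete data apart from the ages $a$. Assume that the projection $p$ to the moduli of stable maps to $D$ is defined, that is, the data are stable. For $r$ larger than a bound independent of $a$, localization for the fiberwise $\C^*$-action gives
\begin{equation}\label{eq:loc}
r^\rho p_*[\bM(P_r,D_\infty)]^{\vir}_{\C^*}
=\sum_\Gamma\mathsf L_\Gamma\Big(\prod_{v\text{ unstable}}\delta_{a_{b(v)},d_{e(v)}}\prod_{v\text{ stable}}t^{\rho_v}\mathsf H_v(t)\Big).
\end{equation}
See \cite[Section 3]{JPPZ20} and \cite[Section 3.4]{FWY21}. The notation is as follows.
\begin{itemize}
\item $\Gamma$ runs over a finite set of bipartite graphs with edge degrees $d_e$, and $v$ runs over the vertices over the zero section.
\item An unstable vertex $v$ has one edge $e(v)$ and one orbifold marking $b(v)$.
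\item At a stable vertex, $\mathsf H_v$ has the ages of the markings at $v$ and the age $1-d_e/r$ for each edge at $v$. Also $r\rho_v=\sum_{b\in v}a_b-\sum_{e\ni v}d_e-\int_{\beta_v}c_1(L)$.
\item $\mathsf L_\Gamma$ is a linear map, Laurent polynomial in $t$ and independent of $r$ and $a$. It multiplies by a constant and by $\big(1+(\ev_e^*c_1(L)-d_e\psi_e)/t\big)^{-1}$ for each edge at a stable vertex. It then attaches the rubber contribution, if the target expands.
\end{itemize}
The references specialize the ages, but the computation does not use this. The sum of the $d_e$ is bounded in terms of the curve class alone. Once $r$ exceeds this bound, the edges contribute no moving weights and no other unstable vertex occurs. A stable vertex contributes
\[
\prod_{e\ni v}\frac{rd_e}{t+\ev_e^*c_1(L)-d_e\psi_e}\sum_j(t/r)^{R-j}c_j(-R\pi_*\mathcal L_r),
\]
where $R=g_v-1+\#\{e\ni v\}+\rho_v$ by Riemann--Roch. Multiplying by $r^{\rho_v}$ gives \eqref{eq:loc}.

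Now degenerate $X_{D,r}$ to the union of $X$ and $P_r$, and apply the degeneration formula \cite{Li,AF} as in \cite[Section 3.4]{FWY21}. Its terms are indexed independently of $r$ and $a$. For large $r$, a connected piece in $P_r$ with unstable projection is a totally ramified cover of a fiber, and it contributes $\delta_{a_b,d}/d$. The other pieces are computed by \eqref{eq:loc}, whose left side is a polynomial in $t$. We conclude:
\begin{equation}\label{eq:shape}
\parbox{0.82\textwidth}{for $r\gg0$ and all $a$, the cycle $\fc^r_{g,\bI,\beta}(a)$ is the $t^0$-coefficient of a finite sum of the same form as the right side of \eqref{eq:loc}, with $\sum_vg_v\le g$ in each term.}
\end{equation}

\begin{prop}\label{prop:smooth}
Theorem \ref{thm:tame} holds when $D$ is smooth and $s=1$.
\end{prop}
\begin{proof}
Let $\Phi=\sum_a\fc^r(a)x^a$. We first show that $r^K\Phi$ is tame for some $K$.

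Consider a graph in \eqref{eq:chiodo}, with one variable $x_h$ for each half-edge. At a vertex, the sum of $x^w$ over all $0\le w_h<r$ with $\sum w_h=d+mr$ is the coefficient of $z^{-d-mr}$ in
\[
\prod_h\frac{1-(x_h/z)^r}{1-x_h/z}.
\]
So it is tame. Add over the finitely many relevant $m$, and multiply over the vertices. Insert the polynomial $\mathsf P_{\Gamma,j}$ with the operators $x_h\partial/\partial x_h$, after clearing powers of $r$. For each edge, set its two variables equal to $z$ and add the coefficients of $z^0$ and $z^r$. At a leg of fixed age $0$ or $1-d_e/r$, take the corresponding coefficient. At the other legs, subtract the part with exponent $0$.

By Lemma \ref{lem:ops}, the generating series of $\mathsf H_v$ is thus tame up to a power of $r$. The integer $\rho_v$ takes finitely many values, and each value singles out a homogeneous part. The factors $\delta_{a_b,d}$ have generating series $x_b^d$. By \eqref{eq:shape}, $r^K\Phi$ is tame.

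For large $M$ we therefore have a finite expansion
\[
\prod_{b<b'}(x_b-x_{b'})^M\,\Phi=\sum_{\nu,m\in\Z^I}\gamma_{\nu,m}(r)\,x^{\nu+rm},
\]
with $\gamma_{\nu,m}$ Laurent polynomials in $r$. For large $r$ the exponents are distinct. Hence $\gamma_{\nu,m}(r)$ is a fixed integral combination of coefficients of monomials $x^{\nu'+rm}$ in $\Phi$. Each of these is zero or of the form $\fc^r(\mu^r)$ with $\mu$ fixed. By Theorem \ref{thm:FWY}, every $\gamma_{\nu,m}$ is a polynomial.
\end{proof}

\subsection{Approximation by local models}
Let $\fP$ be the smooth stack of marked prestable curves with a line bundle. Put $B=\Pp^N\times\Pp^N$ and $\Lambda=\sO(1,-1)$. In a moduli space of stable maps $h:C\to B$, let $U$ be the open substack where $h^*\sO(1,0)$ and $h^*\sO(0,1)$ have no $H^1$. The map $U\to\fP$ given by $h^*\Lambda$ is smooth. For a stack $M$ over $\fP$, put $M_U=M\times_\fP U$.

\begin{lem}\label{lem:approx}
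Let $M\to\fP$ be a connected Deligne--Mumford stack of finite type whose curve has a relatively ample line bundle. For a suitable $U$, the flat pullback $A_*(M)\to A_*(M_U)$ is injective. The same holds for a product of several copies of $\fP$ and a product of $U$'s.
\end{lem}
\begin{proof}
Let $(C,L)$ be the family over $M$. Choose $H$ on $C$ such that $H$ and $H\otimes L$ are fiberwise ample, globally generated and without $H^1$. Take $N>\dim M$. Let $M'\to M$ parametrize $N+1$ sections of $H\otimes L$ without common zero, and $N+1$ such sections of $H$. It is open in a vector bundle, and the complement has fiberwise codimension at least $N$. So $A_*(M)\to A_*(M')$ is injective.

The sections define a map $M'\to M_U$ over $M$. Both stacks are smooth over $M$, so this map has a Gysin pullback, and $A_*(M)\to A_*(M')$ factors through $A_*(M_U)$. For several curves, take the fiber product of the $M'$.
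\end{proof}

We apply the lemma to one connected component at a time. The \emph{local model} is the smooth pair $(P,B)$, where $P=\Pp_B(\Lambda\oplus\sO)$ compactifies the total space of $\Lambda$ and $B$ is the zero section. Let $\mathfrak S\to\fP$ be the derived stack of curves with a line bundle and a section. Then $\mathfrak S_U$ is an open substack of a moduli space of stable maps to $P$.

\subsection{Isotrivial divisors}
We call $D_j$ \emph{isotrivial} if there are a finite \'etale cover $X_j\to X$ and a closed embedding $\widetilde D_j\subset X_j$ over $X$. A smooth $D_j$ is isotrivial, with $X_j=X$.

\begin{prop}\label{prop:iso}
Theorem \ref{thm:tame} holds when every $D_j$ is isotrivial.
\end{prop}
\begin{proof}
Lifting a map $T\to X$ to $X_{D,\br}$ is the same as choosing, for each $j$, an $r_j$th root of the pullback of $\sO(\widetilde D_j)$ and its canonical section to $T\times_XX_j$. \'Etale locally on $X$, this is the definition of the root stack.

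Let $C$ be the universal curve over $\bM_{g,n}(X,\beta)$. Pass to the finite \'etale cover on which the connected components $C_\nu$ of the curves $C\times_XX_j$ are labeled, and so are the points over the markings. Let $M$ be a connected component of this cover. Each $C_\nu$ has a color $j(\nu)$, and it carries a line bundle $L_\nu$ with a section. The pullback of $\bM_{g,\bI,\beta}$ to $M$ is a disjoint union of closed substacks $M_\iota\subset M$. Here $\iota$ sends each $I_i$ injectively to the points over the $i$th marking, preserving colors, and $M_\iota$ is the locus where these points map to the $\widetilde D_j$. Choose $U=\prod U_\nu$ by Lemma \ref{lem:approx} for $M_\iota$. We obtain
\[
\phi:M_U\to\cV=\prod_\nu\mathfrak S_{U_\nu}.
\]

We claim that $\phi$ is quasi-smooth. Let $\mathfrak E$ be the stack of prestable curves with labeled \'etale covers as above. It is \'etale over $\fM$. So $\mathfrak E\to\prod\fM$, given by the $C_\nu$, is a morphism of smooth stacks and is quasi-smooth. Next, since $D$ has normal crossings, $T_X$ surjects onto the sum of the pushforwards of the normal bundles of the $\widetilde D_j$, with kernel $T_X(-\log D)$. Hence
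\[
M\to\mathfrak E\times_{\prod\fM}\prod\mathfrak S
\]
has relative tangent complex $R\pi_*f^*T_X(-\log D)$, where $f$ is the universal map. It is therefore quasi-smooth, and the claim follows.

Let $\ell$ be divisible by all $r_j$. An \'etale cover of an $\ell$-twisted curve is $\ell$-twisted. The same argument thus gives a quasi-smooth map $\phi^\ell:M_U^\ell\to\cV^\ell$ over $\phi$, where $\cV^\ell=\prod_\nu\mathfrak S_{U_\nu}^\ell$. Let $K\to M_U^\ell$ be the stack of lifts to $X_{D,\br}$ with age $a_b/r_b$ at $\iota(b)$ and age zero elsewhere. Let $K'\to\cV^\ell$ be the stack of lifts of the maps $C_\nu\to P$ to the root stacks $P_{B,r_{j(\nu)}}$, with the same ages. By the first paragraph, $K$ is the derived base change of $K'$ along $\phi^\ell$. So $[K]^\vir=\phi^{\ell\,!}[K']^\vir$.

Now push forward. We have $\eta_*\phi^{\ell\,!}=\phi^!\eta_*$, because the pullbacks commute and $\eta_*$ is inverse to $\eta^*$. The normalizations match, because the degrees of the $L_\nu$ of color $j$ add up to $\int_\beta D_j$. Hence
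\begin{equation}\label{eq:transfer}
\fc^\br_{g,\bI,\beta}(a)\big|_{(M_\iota)_U}=\phi^!\Big(\prod_\nu\fc_\nu^{r_{j(\nu)}}(a|_\nu)\Big|_\cV\Big),
\end{equation}
where the $\fc_\nu$ are cycles of the local models.

The stacks $M,M_\iota,U$ and the map $\phi$ do not depend on $\br$ or $a$. Pullback from $\bM_{g,\bI,\beta}$ to the union of the $(M_\iota)_U$ is injective, so it has a linear left inverse. Thus $\fc^\br_{g,\bI,\beta}(a)$ is a finite sum of images, under fixed linear maps, of products of cycles of smooth pairs. Proposition \ref{prop:smooth} finishes the proof.
\end{proof}

\subsection{Degeneration along the deepest stratum}
We prove Theorem \ref{thm:tame} by induction on the sum of the depths of the $D_j$ that are not isotrivial. If the sum is zero, Proposition \ref{prop:iso} applies. Otherwise choose such a $D_j$. Its depth $m$ is at least $2$.

\subsubsection*{Step 1, the degeneration.}
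Let $W$ be the locus where $D_j$ has $m$ branches. It is smooth, closed, and transverse to the other colors. Put $\cX=\operatorname{Bl}_{W\times0}(X\times\A^1)$, and let $\cD$ be the strict transform of $D\times\A^1$. The central fiber is $Y_1\cup_EY_2$, where
\[
Y_1=\operatorname{Bl}_WX,\qquad Y_2=\Pp(N_{W/X}\oplus\sO),\qquad E=\Pp(N_{W/X}).
\]
The divisor $\cD+Y_1+Y_2$ has normal crossings. Consider the pairs $(Y_i,\cD|_{Y_i}+E)$, where $E$ is given a new color.

On $Y_1$, the color $j$ has depth at most $m-1$. On $Y_2$ it is isotrivial: use the pullback of the \'etale cover of $W$ formed by the $m$ branches. The other old colors are pulled back from $X$, so their depths do not increase and the isotrivial ones stay isotrivial. The new color is smooth. By induction, Theorem \ref{thm:tame} holds for both pairs.

Let $\mathcal B=[\A^2/\C^*]$, with weights $1,-1$ on the coordinates $x,y$, mapping to $\A^1$ by $xy$. The divisors $Y_2$ and $Y_1$ define a map $\cX\to\mathcal B$ over $\A^1$. The composite $\cX_{\cD,\br}\to\mathcal B$ is smooth, again by the normal crossings property.

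Let $M\to\A^1$ be the analogue of $\bM_{g,\bI,\beta}$ for the fibers of $(\cX,\cD)$. It has a proper map to $\bM_{g,\bI,\beta}\times\A^1$, which is an isomorphism over $\C^*$. The line bundle $\sO(Y_2)$ defines a map $M\to\fP$. Choose $U$ by Lemma \ref{lem:approx} for the central fiber $M_0$. This choice does not depend on $\br$ or $a$.

\subsubsection*{Step 2, the formula on the local model.}
The space $B\times_{B\C^*}\mathcal B$ is the total space of $\Lambda\oplus\Lambda^{-1}$. It is open in the simple degeneration $\operatorname{Bl}_{B\times0}(P\times\A^1)$, whose central fiber consists of two $\Pp^1$-bundles meeting along $B$. Let $\cV\to\A^1$ be the stack of stable maps to the fibers which land in this open set and project to a map in $U$. It is the base change along $U\to\fP$ of the stack of prestable maps to the fibers of $\mathcal B\to\A^1$.

The degeneration formula \cite{Li,AF} computes the specialization to $\cV_0$ of the virtual class of $\cV|_{\C^*}$. It is a finite sum over bipartite graphs $G$ with edge degrees $d_e>0$. Each graph has weight $\prod d_e/|\Aut G|$, and it contributes the gluing along the diagonal of $B$ of one relative class for each vertex.

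By Theorem \ref{thm:FWY}, each relative class is the constant term of a polynomial in $u$, given by the $u$th root stack along $B$. We extract constant terms by Lagrange interpolation. This gives a finite set of integers $u$, which we may take as large as we like, and rational numbers $\gamma_u$, such that
\begin{equation}\label{eq:model}
\operatorname{sp}[\cV|_{\C^*}]^\vir=\sum_u\gamma_u\sum_G\frac{\prod d_e}{|\Aut G|}[\cV_{G,u}]^\vir\quad\text{in }A_*(\cV_0).
\end{equation}
Here $\cV_{G,u}$ parametrizes one twisted map for each vertex, to the $u$th root stack of the corresponding component, with ages $d_e/u$ at the edges. The coarse maps are required to glue to a point of $\cV_0$.

\subsubsection*{Step 3, pull back to $\cX$.}
Fix $\br$ and $a$, and let $\ell$ be divisible by all $r_j$ and all $u$. Let $K$ be the stack of stable maps from $\ell$-twisted curves to the fibers of $\cX_{\cD,\br}$, with labeled ages $a$. It is proper over $M$. The map $\cX_{\cD,\br}\to\mathcal B$ is smooth and factors through $\cX$, so it induces a quasi-smooth map $\phi:K_U\to\cV^\ell$. We apply $\phi^!\eta^*$ to \eqref{eq:model}. Since virtual pullback commutes with specialization, the left side becomes the specialization of the virtual class of $K_U|_{\C^*}$.

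On the right side, use $\ell$-twisted curves at the vertices. Let $\cV'_{G,u}\to\cV_{G,u}$ be the gerbe of gluings of these curves into one $\ell$-twisted curve. It has degree $\ell^{-e(G)}$ and maps to $\cV_0^\ell$. As $\eta^*$ is inverse to $\eta_*$, we have $\eta^*[\cV_{G,u}]^\vir=\ell^{e(G)}[\cV'_{G,u}]^\vir$ in $A_*(\cV_0^\ell)$.

The preimages in $\cX_{\cD,\br}$ of the two axes and the origin of $\mathcal B$ are the root stacks of $Y_1$, $Y_2$ and $E$ along $\cD$. A map from a glued curve is a collection of maps from its pieces, identified at the nodes. So the derived base change of $\cV'_{G,u}$ along $\phi$ parametrizes the following data:
\begin{itemize}
\item an $\ell$-twisted curve glued from pieces according to $G$;
\item a stable map from each piece to the root stack of order $(\br,u)$ of the corresponding pair $(Y_i,\cD|_{Y_i}+E)$;
\item for each edge, an isomorphism between the two induced maps from the nodal gerbe to the root stack of $(E,\cD|_E)$;
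\item a point of $U$ over the resulting point of $\fP$.
\end{itemize}
Lemma \ref{lem:node}, applied to $(E,\cD|_E)$, computes the pushforward of its virtual class to $(M_0)_U$. The degree of the gerbe cancels $\ell^{e(G)}$. The factors $\prod r_b$ are absorbed by the normalization as in \eqref{eq:orbglue}, and the normalizing exponent for the new color is zero.

Both sides of the resulting identity are pulled back from $M_0$. By Lemma \ref{lem:approx} the identity holds on $M_0$. We push it forward to $\bM_{g,\bI,\beta}$. There the left side is the specialization of a constant family of cycles, and we get
\begin{equation}\label{eq:degen}
\fc^\br_{g,\bI,\beta}(a)=\sum_u\gamma_u\sum_G\frac{\prod d_e}{|\Aut G|}\sum_J\frac1{|\Aut J|}\sum_k\Delta^!_J\prod_v\fc_v^{\br,u}(a,k,r-k;d).
\end{equation}
The graphs now carry curve classes in $Y_1$ and $Y_2$. The $J=(J_e)$ are types for $(E,\cD|_E)$, and $k$ runs over their age vectors. The $\fc_v^{\br,u}$ are cycles of the two pairs from Step 1, with ages $d_e/u$ along $E$.

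\subsubsection*{Step 4, conclusion.}
Only finitely many $G$ and $J$ occur in \eqref{eq:degen}, and they do not depend on $\br$, $a$ or $u$. By induction, the generating series of each $\fc_v^{\br,u}$ is tame. We take the integers $u$ in Step 2 large enough for all these expressions to be valid. Fixing $u$ and taking a fixed coefficient in the variables of the new color leaves a tame family in the old colors. The sum over $k$ is an iterated trace. Hence the generating series of \eqref{eq:degen} is tame, and Theorem \ref{thm:tame} is proved. \qed

\section{A finite form of the loop axiom}

From now on every $D_j$ is smooth, and $\Omega$ is evaluated at $\br=0$. For $k\in\Z^s$, let $J=\{j:k_j\ne0\}$, so that $D_J=\bigcap_{j\in J}D_j$. Put
\[
F(k)=\sum_i\Omega_{g,n+2}(\underline\alpha,[e_i]_k,[e^i]_{-k}),
\]
and let $\nabla_j$ be the backward difference in $k_j$.

\begin{thm}\label{thm:finite}
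For a simple normal crossings pair,
\[
\xi^*\Omega_{g+1,n}(\underline\alpha)=(-1)^s\sum_{k\in\Z^s}\prod_{j=1}^s\binom{k_j}{2g+1}\cdot(\nabla_1\cdots\nabla_s)^{2g+1}F(k).
\]
In each curve class, only finitely many terms are nonzero.
\end{thm}

This follows from a degree bound. For fixed contact orders, the degree in $r$ is bounded in \cite{TYpoly}. With a pair of mid-ages, \cite[Theorem 1.3]{You} bounds by $2g$ the degree in $r$ of each coefficient of a power of $k$. We need the total degree.

\begin{prop}\label{prop:degree}
Let $D$ be smooth and fix $\mu$. The polynomial $Q(k,r)$ that gives the genus $g$ cycle $\fc^r(\mu^r,k,r-k)$ for $N<k<r-N$ has total degree at most $2g$.
\end{prop}
\begin{proof}
We use the notation of Section \ref{sec:smooth}. All classes below lie in fixed finite-dimensional spaces, so $O$-notation makes sense. Consider $\mathsf H(t)$ with $n$ markings. Let $\delta\in\{0,1\}$ pairs of them have ages $k/r$, $1-k/r$. Let the others have ages $\mu_i/r$ mod $1$, for fixed integers $\mu_i$ with $\sum\mu_i=\int_\beta c_1(L)$. We claim that
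\begin{equation}\label{eq:growth}
\mathsf H(t)=O(r^{2g})\quad\text{uniformly for }N<k<r-N,
\end{equation}
if $N$ is large. We use induction on the size $2g-2+n+3\deg\beta$, where the degree is taken with respect to an ample class on $D$.

By \eqref{eq:chiodo}, $\mathsf C_j=O(r^{2g-1})$. The coefficient $r^{j+1-g}\mathsf C_j$ of $\mathsf H$ is therefore $O(r^{g+j})$. Only $j\le g$ contribute to the non-negative powers of $t$ in $t^\delta\mathsf H$, so these coefficients are $O(r^{2g})$.

For the negative powers, apply \eqref{eq:loc} to maps of genus $g$ that project to the class $\beta$. Make each marking with $\mu_i<0$ a relative marking of order $-\mu_i$, and keep the ages of the other markings. Exactly one graph has an unexpanded target. It contributes
\begin{equation}\label{eq:main}
t^\delta\mathsf H(t)\prod_{\mu_i<0}\Big(1+\frac{\ev_i^*c_1(L)+\mu_i\psi_i}{t}\Big)^{-1},
\end{equation}
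up to a nonzero constant independent of $r$ and $k$.

Consider any other graph. The size is additive and non-negative on the vertices, and the rubber has positive size by stability. So each stable vertex over the zero section has smaller size. If $N$ is large, the congruence condition on the ages forces the two markings of the pair onto the same stable vertex. By induction the graph contributes $O(r^{2\sum g_v})$, which is $O(r^{2g})$.

The left side of \eqref{eq:loc} has no negative powers of $t$. So the polar part of \eqref{eq:main} is $O(r^{2g})$. The product in \eqref{eq:main} is a fixed invertible element of the form $1+O(t^{-1})$. Hence the non-negative part of \eqref{eq:main} is $O(r^{2g})$ as well, and \eqref{eq:growth} follows.

In \eqref{eq:shape}, the pair again lies on one stable vertex when $N$ is large. Thus $Q(k,r)=O(r^{2g})$ on $N<k<r-N$. Letting $r\to\infty$ with $k/r\in(0,1)$ fixed shows that $Q$ has no homogeneous part of degree above $2g$.
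\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $\mathcal F_m$ be the space of functions on $\Z$ that agree with a polynomial of degree less than $m$ outside a finite set. For $f\in\mathcal F_m$, the function $\nabla^mf$ has finite support, and
\begin{equation}\label{eq:parts}
\rsum_kf(k)=(-1)^m\sum_k\binom km\nabla^mf(k).
\end{equation}
Indeed, both sides vanish on polynomials. For finitely supported $f$, sum by parts $m$ times.

Apply \eqref{eq:transfer} with $X_j=X$, so that every $C_\nu$ equals $C$. For fixed $\beta$ and $J$, it writes $F(k)$ as a linear image of products of genus $g$ cycles of local models, where the $j$th factor depends only on $k_j$. By Proposition \ref{prop:degree}, each factor lies in $\mathcal F_{2g+1}$. So every coordinate of $F$ lies in $\mathcal F_{2g+1}^{\otimes s}$. Apply \eqref{eq:parts} in each variable of the loop axiom.
\end{proof}

Finally, we show that neither the exponent nor the regularization can be changed. Put $\mathcal F=\bigcup_m\mathcal F_m$.

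\begin{prop}\label{prop:sharp}
Take $(X,D)=(\Pp^1,\mathrm{pt})$, $\beta=0$, $n=1$ and $\underline\alpha=1$.
\begin{enumerate}
\item For every $g$, the function $\nabla^{2g}F$ does not have finite support.
\item Let $\Sigma$ be a linear functional on $\mathcal F$ that extends finite summation and is invariant under $k\mapsto-k$. If the loop axiom holds in this example for all $g$ with $\Sigma$ as the sum, then $\Sigma$ is the regularized sum.
\end{enumerate}
\end{prop}
\begin{proof}
Let $k\neq0$. The graph sum of \cite[Theorem 3.13]{FWY21} then has a single term, the rubber class. So $F(k)$ is the double ramification cycle $\DR_g(0,k,-k)$. By \cite[Theorem 1]{BSSZ},
\[
p_g(k):=\int_{\bM_{g,3}}\psi_1^{2g}F(k)=[z^{2g}]\frac{\mathcal S(kz)^2}{\mathcal S(z)},\qquad\mathcal S(z)=\frac{\sinh(z/2)}{z/2}.
\]
This is an even polynomial of degree exactly $2g$, which proves (1).

For (2), consider the difference between $\Sigma$ and the regularized sum. It vanishes on finitely supported functions, and by symmetry on odd polynomials. By Theorem \ref{thm:cohft} and the hypothesis, it vanishes on every $p_g$. These functions span $\mathcal F$.
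\end{proof}

\end{document}
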